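# Compactness theorems for the complex anti-self dual equations with any compact structure group

Claude

*Autonomous unpublished manuscript*

Taubes described the limits of divergent sequences of solutions to the SL(2;ℂ) anti-self dual equations on a compact 4-manifold. This paper treats the complexification of any compact, connected Lie group. The orbits of the renormalized Higgs fields converge uniformly on the whole manifold to a Hölder continuous, multivalued harmonic 1-form with 2-rectifiable singular set. When this limit is regular at some point, as it always is in rank one, the connections converge smoothly off that set.

## 1. Introduction

Theorems 1.1 and 1.2 extend the compactness theorem of [T1] from SO(3) to all compact, connected groups, and they sharpen it for SO(3). Both come from the a priori estimate in Theorem 1.3.

### a) The equations

Let $X$ be a closed, connected, oriented Riemannian 4-manifold. Let $G$ be a compact, connected Lie group with an invariant inner product on its Lie algebra $\mathfrak g$, and let $P\to X$ be a principal $G$ bundle. The equations for a connection $A$ and an $\operatorname{ad}P$ valued 1-form $\mathfrak a$ are

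$$(F_A-\mathfrak a\wedge\mathfrak a)^+=0,\qquad (d_A\mathfrak a)^-=0,\qquad d_A{*}\mathfrak a=0. \tag{1.1}$$

Flat connections $A+i\mathfrak a$ with $d_A{*}\mathfrak a=0$ are solutions. On a closed manifold, a solution to any member of the Kapustin–Witten family solves (1.1) for one of the two orientations [KW]. The Chern–Weil formula for $A+i\mathfrak a$ gives a number $E$, depending only on $P$, with

$$\int_X\big(|F_A-\mathfrak a\wedge\mathfrak a|^2+|d_A\mathfrak a|^2\big)=E. \tag{1.2}$$

Most of the analysis works in a wider setting. Let $X$ have dimension $m\ge3$, and let $S,S'$ be Euclidean bundles with metric connections. Let $\gamma:TX\to\operatorname{Hom}(S,S')$ be covariantly constant, with $|\gamma(v)s|=|v||s|$. Put $\mathcal D=\sum_i\gamma_i\nabla_i$ and write $\mathcal D^\dagger\mathcal D=\nabla^\dagger\nabla+\mathcal R$. The wider system asks that a section $\mathfrak a$ of $S\otimes\operatorname{ad}P$ obey

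$$\mathcal D_A\mathfrak a=0,\qquad \nabla_A^\dagger\nabla_A\mathfrak a+\sum_j[\mathfrak a_j,[\mathfrak a,\mathfrak a_j]]+\mathcal R\mathfrak a=0, \tag{1.3}$$

where the $\mathfrak a_j$ are its components in an orthonormal frame of $S$.

Solutions to (1.1) obey (1.3) with $S=T^*X$ and $\mathcal D=d^\dagger\oplus\sqrt2\,d^-$. Indeed, the gauge curvature term in the Weitzenböck formula is $2\sum_j[F^+_{jl},\mathfrak a_j]$, and by (1.1) and the Jacobi identity this equals $\sum_j[\mathfrak a_j,[\mathfrak a_l,\mathfrak a_j]]$. Flat connections with $d_A{*}\mathfrak a=0$ obey (1.3) in every dimension. So do suitably normalized solutions to the Vafa–Witten equations.

### b) Earlier work

Taubes [T1] treats $G=\mathrm{SO}(3)$. His limit is a $\mathbb Z/2$ harmonic 1-form with zero set $Z$. Its continuity, and uniform convergence to it, are proved away from a finite set $\Theta$. The connections converge in $L^2_1$ on compact subsets of $X-(Z\cup\Theta)$. Taubes [T2] and Zhang [Z] studied $Z$, and Zhang proved that it is rectifiable with locally finite measure.

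Parker [P, Theorem 1.3] obtains smooth convergence under the additional assumption of stronger Sobolev convergence. His Remark 1.4 leaves open whether that assumption holds. Related rank one theorems are in [T3] and [WZ].

The higher rank results known to me use holomorphic spectral data. They are due to Mochizuki [M] on Riemann surfaces, and to He [H] and Chen [C] on Kähler manifolds. He's theorem on the connections assumes, as the last bullet of Theorem 1.1 does, that the limit is regular somewhere.

### c) Notions and terminology

Fix a maximal torus $T$ with Lie algebra $\mathfrak t$ and Weyl group $W$. An element of $S_x\otimes\mathfrak g$ is *commuting* if its components commute. The $G$ orbits of commuting elements form the space $(S_x\otimes\mathfrak t)/W$. A point of this space is *regular* if its stabilizer in $W$ is trivial.

A section $a$ of $S\otimes\operatorname{ad}P$ determines a $G$ orbit $[a](x)\subset S_x\otimes\mathfrak g$ at each point. Orbits are metrized by the distance between them, and parallel transport in $S$ is used to compare orbits over nearby points.

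If $\nu$ is a continuous section of $(S\otimes\mathfrak t)/W$, its *singular set* $Z$ is the closed set where the order of the stabilizer of $\nu$ is not locally constant. A set is *$k$-rectifiable* if countably many Lipschitz images of $\mathbb R^k$ cover it up to an $\mathcal H^k$ null set.

### d) The theorems

Sequences with bounded $L^2$ norms of $\mathfrak a$ are covered by Uhlenbeck's theorem [U], as in [T1]. The next theorem concerns the other case.

**Theorem 1.1**: *Let $\{(A_n,\mathfrak a_n)\}$ be solutions to (1.1) with $r_n=\|\mathfrak a_n\|_{L^2}\to\infty$, and put $a_n=r_n^{-1}\mathfrak a_n$. There are a subsequence and a section $\nu$ of $(T^*X\otimes\mathfrak t)/W$ with the following properties.*

- *The section $\nu$ has $L^2$ norm 1 and is Hölder continuous on all of $X$, with an exponent $\alpha>0$ that depends only on $G$. The orbits $[a_n]$ converge to $\nu$ uniformly on all of $X$.*
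- *The singular set $Z$ is 2-rectifiable. On $X-Z$, $\nu$ is a closed and coclosed 1-form with values in a flat bundle $\mathcal I$. This bundle has finite monodromy, and its fiber is a subspace of $\mathfrak t$.*
- *In $L^2(X)$, $|\nabla_{A_n}a_n|\to|\nabla\nu|$ and $r_n|a_n\wedge a_n|\to0$. The integral of $|\nabla\nu|^2$ over a ball of radius $\rho$ is $O(\rho^{2+2\alpha})$.*
- *Suppose that $\nu$ is regular at some point; this is automatic if $G$ has rank one. Then $Z$ is the set where $\nu$ is not regular. After automorphisms of $P|_{X-Z}$, the pairs $(A_n,a_n)$ converge in $C^\infty$ on compact subsets of $X-Z$ to a pair $(A_\Delta,\sigma_\Delta(\nu))$. Here $\sigma_\Delta:\mathcal I\to\operatorname{ad}P$ is an $A_\Delta$-covariantly constant isometry onto a bundle of Cartan subalgebras. The curvature of $A_\Delta$ takes values in this bundle, is anti-self dual, and obeys $\int_{X-Z}|F_{A_\Delta}|^2\le E$.*

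For SO(3), this removes the set $\Theta$ from Taubes's theorem, shows that curvature can concentrate only on $Z$, and gives Parker's conclusion without his additional assumption.

The next theorem describes the connections near any point, with no regularity assumption.

**Theorem 1.2**: *The subsequence in Theorem 1.1 can be chosen so that the following holds for a finite set $\Theta$ of points where $\nu$ is not regular. The set $\Theta$ is empty if $E=0$. Fix $x\in X$, and let $L\subset G$ be the stabilizer of a representative of $\nu(x)$, with Lie algebra $\mathfrak l$. There are a ball $B$ about $x$, a number $\kappa>1$ and, for large $n$, reductions of $P|_B$ to $L$. Write $A_n=\hat A_n+\mathfrak b_n$ and $\mathfrak a_n=\hat{\mathfrak a}_n+\mathfrak c_n$ according to $\mathfrak g=\mathfrak l\oplus\mathfrak l^\perp$. Then:*

- *$\sup_B|\mathfrak c_n|+\|\mathfrak b_n\|_{L^2(B)}\le\kappa e^{-r_n/\kappa}$.*
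- *If $x\notin\Theta$, then $\mathfrak b_n$, $\mathfrak c_n$ and each of their $\hat A_n$-covariant derivatives are exponentially small in $r_n$, uniformly on $B$. The components of $F_{\hat A_n}$ and $r_n^{-1}\hat{\mathfrak a}_n$ in the center of $\mathfrak l$ are bounded in every $C^k(B)$.*

The underlying estimate assumes no bound on the curvature.

**Theorem 1.3**: *Let $X$ be closed and connected, of dimension $m\ge3$. There are $\alpha\in(0,1)$, depending only on $G$ and $\gamma$, and $\kappa>1$ with the following significance. Let $(A,\mathfrak a)$ solve (1.3), put $r=\|\mathfrak a\|_{L^2}$, and let $B$ be a ball of radius $\rho\le\kappa^{-1}$. There is a commuting element $p$ such that*

$$\sup_B\operatorname{dist}([\mathfrak a],G\cdot p)^2+\rho^{2-m}\int_B\Big(|\nabla_A\mathfrak a|^2+\sum_{j,l}|[\mathfrak a_j,\mathfrak a_l]|^2\Big)\le\kappa\,(r\rho^\alpha+\rho^{-1})^2 .$$

*Moreover, the first three bullets of Theorem 1.1 hold for sequences of solutions to (1.3). In this version $\nu$ is a section of $(S\otimes\mathfrak t)/W$, it obeys $\mathcal D\nu=0$ off $Z$, the set $Z$ is $(m-2)$-rectifiable, and the energy on a ball is $O(\rho^{m-2+2\alpha})$.*

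### e) What is not proved

The last bullet of Theorem 1.1 fails without its hypothesis. Take $G=\mathrm U(1)\times\mathrm{SU}(2)$, take $\mathfrak a_n$ to be $n$ times a central harmonic 1-form, and take $A_n$ to be a bubbling sequence of instantons. Then $Z$ is empty and the connections do not converge on $X$.

I do not know whether, when $\nu$ is nowhere regular, the connections always converge off some larger set of dimension 2. Theorem 1.2 confines this question to the semisimple part of $\hat A_n$. Finiteness of $\mathcal H^2(Z)$ in higher rank is not proved. The other Kapustin–Witten equations on cylinders, which [T1] also considers, are not treated.

### f) Outline of the proofs

Section 2 contains the main new idea. It constructs invariant functions that are comparable to the squared distance from a given commuting orbit and are strictly subharmonic along solutions. The mechanism is the refined Kato inequality, which goes back to Stein and Weiss [SW]. The patching by regularized maxima is borrowed from the theory of plurisubharmonic functions.

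Section 3 deduces the a priori estimate. Section 4 studies multivalued solutions of $\mathcal D\nu=0$. It uses Almgren's frequency function [Al], as [T2] does in rank one, and the method of Naber and Valtorta [NV] as adapted in [DMSV] and [Z]. Section 5 completes the proofs. Exponential decay of the kind found there appears in [M], [H] and [P].

### g) Conventions

The symbols $c_0$ and $c$ denote large and small positive constants. They may change between appearances and never depend on $n$. The Laplacian is $\Delta=-d^\dagger d$. A geodesic ball of radius $\rho$ is written $B_\rho$, and $\operatorname{av}_B$ is the average over $B$. The array of commutators $[a_j,a_l]$ is written $[a,a]$.

## 2. Subharmonic functions that vanish on one orbit

In this section $G$ is a compact Lie group, possibly disconnected, and $S$ is a Euclidean vector space. Put $V=S\otimes\mathfrak g$, let $\mathcal C\subset V$ be the cone of commuting elements, and write $D_p(a)=\operatorname{dist}(a,G\cdot p)$.

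Fix a subspace $\mathcal A\subset\mathbb R^M\otimes S$ that contains no tensor of rank one. A *jet* is an element $\xi=(\xi_1,\dots,\xi_M)$ of $\mathcal A\otimes\mathfrak g\subset V^M$. For a function $f$ on $V$, put

$$H_f(a;\xi)=\sum_i f''(a)(\xi_i,\xi_i).$$

Call $f$ *strongly subharmonic* on a set if $H_f\ge c|\xi|^2$ there for all jets.

**Proposition 2.1**: *There is $\kappa>1$, depending only on $G$, $S$ and $\mathcal A$, with the following properties.*

- *For each $p\in\mathcal C$ there is a smooth invariant function $u_p$ on $V$ with*
$$\kappa^{-1}D_p^2\le u_p\le\kappa D_p^2,\qquad |u_p''|\le\kappa,\qquad H_{u_p}(a;\xi)\ge\kappa^{-1}|\xi|^2 .$$
- *Every $a\in V$ obeys $\operatorname{dist}(a,\mathcal C)^2\le\kappa|[a,a]|$.*

The proof is in Section 2c. In Sections 2a and 2b, $p\in\mathcal C$ is fixed, $D=D_p$, and constants may depend on $p$.

### a) Coordinates near a commuting orbit

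Let $L$ be the stabilizer of $p$. Write $v=v^0+v^1$ for the splitting $V=(S\otimes\mathfrak l)\oplus(S\otimes\mathfrak l^\perp)$. Choose a Cartan subalgebra that contains the components of $p$. Then $\mathfrak l^\perp$ is the sum of the root planes $\mathfrak g_\lambda$ for which $\lambda(p)\in S$ is not zero.

The tangent space to the orbit at $p$ is $\bigoplus\lambda(p)\otimes\mathfrak g_\lambda$. The normal space is $(S\otimes\mathfrak l)\oplus N$, where $N=\bigoplus\lambda(p)^\perp\otimes\mathfrak g_\lambda$. Let $\pi$ be the projection to $N$.

By the tubular neighborhood theorem, any $a$ with $D(a)$ small is conjugate to $p+y+z$ with $y\in S\otimes\mathfrak l$ and $z\in N$. The pair $(y,z)$ is unique up to $L$, and $D^2=|y|^2+|z|^2$.

**Lemma 2.2**: *Let $a=p+y+z$ with $D$ small. Given $v\in V$, write $a+tv=\operatorname{Ad}(e^{\zeta(t)})(p+y(t)+z(t))$ with $\zeta(t)\in\mathfrak l^\perp$ and $\zeta(0)=0$.*

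- *At $t=0$,*
$$|\zeta'|\le c_0|v^1|,\quad |y'-v^0|\le c_0|z||v^1|,\quad |z'-\pi v^1|\le c_0D|v^1|,\quad |y''|+|z''|\le c_0|v^1||v|.$$
- *Every jet obeys $|\xi^1|\le c_0|\pi\xi^1|$.*
- *$|z|\le c_0|[a,a]^1|$. In particular, $z=0$ if $a$ is commuting.*

***Proof of Lemma 2.2***: One derivative gives $v=[\zeta',a]+y'+z'$. The two components of this equation are

$$v^1=[\zeta',p]+z'+O(D|\zeta'|),\qquad v^0=y'+[\zeta',z]^0 .$$

The map $(\zeta',z')\mapsto[\zeta',p]+z'$ is an isomorphism onto $S\otimes\mathfrak l^\perp$, so the first three bounds follow. A second derivative gives

$$[\zeta'',a]+y''+z''=-[\zeta',[\zeta',a]]-2[\zeta',y'+z'].$$

The right side is $O(|v^1||v|)$, and this gives the fourth bound.

Suppose that $\pi\xi^1=0$. Then the component of $\xi$ along any vector of $\mathfrak g_\lambda\subset\mathfrak l^\perp$ is an element of $\mathcal A$ of the form $t\otimes\lambda(p)$, so it vanishes. Thus $\xi^1=0$, which proves the second bullet.

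Finally, $[a_j,a_l]^1=[p_j,z_l]-[p_l,z_j]+O(D|z|)$. On $\mathfrak g_\lambda$ the leading term is, up to a rotation of that plane, the wedge product of $\lambda(p)$ with $z$. This map is injective on $\lambda(p)^\perp$. ∎

The first bullet implies that

$$\tfrac12H_{D^2}=|\xi^0|^2+|\pi\xi^1|^2+O(D)|\xi|^2 . \tag{2.1}$$

By the second bullet, $D^2$ is therefore strongly subharmonic near the orbit.

### b) A function that separates the orbit from the rest of $V$

Let $\widetilde{\max}$ denote the convolution of $\max(s,t)$ with an even, nonnegative kernel of small support. It is smooth, convex and no less than the maximum. Its partial derivatives are nonnegative with sum 1, and it equals the maximum unless $|s-t|$ is small. It therefore preserves strong subharmonicity.

**Lemma 2.3**: *Suppose that $|p|=1$, and fix $\delta>0$. There is a smooth invariant function $\psi$ on $V$ that has bounded Hessian, is strongly subharmonic on $V$, is negative on $G\cdot p$, and obeys $\psi\ge c(1+|a|^2)$ where $D\ge\delta$.*

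***Proof of Lemma 2.3***: The proof has four steps. Let $K$ be the convex hull of the orbit, and put $\sigma=1-|a|^2$.

Step 1: Take $a\in K$, conjugated so that $p$ is a nearest point of the orbit. Then $a=p+y+z$ as above. This step proves that

$$\tfrac12\sigma\le|y|\le D\le c_0\sigma . \tag{2.2}$$

Write $a=\int q\,d\mu(q)$ with $\mu$ a probability measure on the orbit. Then

$$D^2\le\int|q-a|^2d\mu=\sigma,\qquad \int|q-p|^2d\mu=\sigma+D^2=-2\langle p,y\rangle .$$

The second identity gives $\sigma\le2|y|$. The orbit is a compact submanifold, so the component of $q-p$ normal to it at $p$ is $O(|q-p|^2)$. Averaging this bound gives $D\le c_0(\sigma+D^2)\le2c_0\sigma$.

Step 2: This step finds $\theta<1$ and $\delta_0\in(0,\delta)$ such that $D^\theta$ is strongly subharmonic at each point of $K\cap\{0<D\le\delta_0\}$.

Let $e=(y+z)/D$, and let $\xi^\perp=\xi^0+\pi\xi^1$. By (2.2), the component $e^0$ has norm at least $c$. For all unit normal vectors $e$ with this property, and all jets,

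$$\sum_i\langle e,\xi_i\rangle^2\le\kappa_1|\xi^\perp|^2\quad\text{with a fixed }\kappa_1<1 . \tag{2.3}$$

To see this, suppose that equality holds in the Cauchy–Schwarz inequality, so that $\xi^\perp=t\otimes e$ for some $t\in\mathbb R^M$. Then $t\otimes e^0=\xi^0$ lies in $\mathcal A\otimes\mathfrak l$, and this forces $t=0$. The jets with $|\xi^\perp|=1$ form a compact set by Lemma 2.2, so (2.3) follows.

The gradient of $D$ is $e$. Hence (2.1) and (2.3) give

$$H_{D^\theta}\ge\theta D^{\theta-2}\Big(\big(1-(2-\theta)\kappa_1\big)|\xi^\perp|^2-c_0D|\xi|^2\Big).$$

Choose $\theta<1$ with $(2-\theta)\kappa_1<1$, and then choose $\delta_0$ small.

Step 3: Put $\psi_0=D^\theta-\ell\sigma$. By (2.2), $\ell>0$ can be chosen so that $\psi_0<0$ on $K\cap\{D=\delta_0\}$. As $-\sigma$ is convex, $\psi_0$ is strongly subharmonic on the set in Step 2.

On $K$ one has $\psi_0\ge D^\theta-2\ell D$. Since $\theta<1$, there are $\delta_1\in(0,\delta_0)$ and $b>0$ with $\psi_0>4b$ on $K\cap\{D=\delta_1\}$. Using a kernel of width much less than $b$, define

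$$\psi_1=\begin{cases}\widetilde{\max}(\psi_0,\ b-\tfrac b4\sigma)& D\le\delta_1,\\ \widetilde{\max}(\psi_0,\ 3b-\tfrac b4\sigma)&\delta_1\le D\le\delta_0,\\ 3b-\tfrac b4\sigma& D\ge\delta_0.\end{cases}$$

These formulas agree near the two interfaces in $K$. Near the orbit, where $\psi_0$ is not smooth, $\psi_1=b-\frac b4\sigma$. So $\psi_1$ is smooth near $K$ and strongly subharmonic at each point of $K$.

By compactness, $\psi_1$ is strongly subharmonic on the closed $\varepsilon$-neighborhood $K_\varepsilon$ of $K$ for some $\varepsilon>0$. It equals $b$ on the orbit. If $\varepsilon$ is small, it exceeds $\frac52b$ on $K_\varepsilon\cap\{D\ge\delta_1\}$.

Step 4: Let $h$ be the mollification of $\operatorname{dist}(\cdot,K)$ by a radial kernel of radius $\varepsilon/10$. It is invariant and convex, with bounded Hessian. Put $\psi_2=\ell'(h-\frac\varepsilon2)+|a|^2$.

For large $\ell'$, $\psi_2<\psi_1-1$ on $K$. Also $\psi_2>\psi_1+1$ near $\partial K_\varepsilon$, and $\psi_2>2b+1+|a|^2$ outside $K_\varepsilon$. Set $\psi=\widetilde{\max}(\psi_1,\psi_2)-2b$ on $K_\varepsilon$, and $\psi=\psi_2-2b$ elsewhere. ∎

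### c) Proof of Proposition 2.1

Descending chains of closed subgroups terminate. The proposition can therefore be assumed for all proper closed subgroups of $G$.

*Part 1*: The first bullet is preserved by translation by $G$-fixed vectors and by the scaling $u_{tp}(a)=t^2u_p(a/t)$. For $p=0$, take $u_0=|a|^2$. It remains to treat unit vectors $p\in\mathcal C$ orthogonal to the fixed vectors. These form a compact set, so it is enough to find one $\kappa$ for all $q\in\mathcal C$ near such a $p$.

The stabilizer $L$ of $p$ is a proper subgroup. By Lemma 2.2, $q$ can be conjugated into $S\otimes\mathfrak l$, with $|q-p|=D_p(q)$. Let $u^L_q$ be the function on $S\otimes\mathfrak l$ supplied by the induction. Define an invariant function near $G\cdot p$ by

$$f_q(p+y+z)=u_q^L(p+y)+|z|^2 .$$

Suppose that $|q-p|<\delta$ and $D_p<\delta$. The gradient of $u_q^L$ is then $O(\delta)$, so Lemma 2.2 gives

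$$H_{f_q}\ge c|\xi^0|^2+2|\pi\xi^1|^2-c_0\delta|\xi|^2 .$$

Fix $\delta$ small. Then $f_q$ is strongly subharmonic with bounded Hessian on the tube $\{D_p<\delta\}$, uniformly in $q$.

On this tube $f_q$ is comparable to $\operatorname{dist}(p+y,L\cdot q)^2+|z|^2$, which is at least $D_q^2$. The square root of this expression vanishes on $G\cdot q$ and is uniformly Lipschitz on $\{D_p<3\delta\}$. It is therefore at most $c_0D_q$ on the smaller tube. Thus $f_q$ is comparable to $D_q^2$.

Take $\psi$ from the $\delta/2$ version of Lemma 2.3. For small $\varepsilon>0$, put $u_q=\widetilde{\max}(\varepsilon f_q,\psi)$ on the tube and $u_q=\psi$ outside it. With a narrow kernel, $u_q=\psi$ where $D_p\ge\delta/2$, and $u_q=\varepsilon f_q$ on a tube $\{D_p<\delta'\}$ that does not depend on $q$. If $|q-p|<\delta'/2$, then outside this last tube both $u_q$ and $D_q^2$ are comparable to $1+|a|^2$. This proves the first bullet.

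*Part 2*: The same symmetries reduce the second bullet to unit vectors orthogonal to the fixed vectors. By compactness, it is enough to prove it near such a vector $p$ that lies in $\mathcal C$. For $a=p+y+z$,

$$|[p+y,p+y]|\le|[a,a]|+c_0|z|^2,\qquad |z|\le c_0|[a,a]| .$$

The inductive bound for $p+y\in S\otimes\mathfrak l$ now gives the bound for $a$. ∎

## 3. The a priori estimate

Let $B_R$ be a small ball. Trivialize $TX$, $S$ and $S'$ on it by radial parallel transport. Then $\gamma$ is constant, and the connection on $S$ is $d+\omega$ with $\omega$ and $\nabla\omega$ bounded. For a solution to (1.3) on $B_R$, put

$$e=|\nabla_A\mathfrak a|^2+|[\mathfrak a,\mathfrak a]|^2,\qquad \mathcal E(\rho)=\min_{p\in\mathcal C}\ \sup_{B_\rho}D_p(\mathfrak a).$$

**Proposition 3.1**: *There are $\alpha\in(0,1)$ and $\kappa>1$ such that, if $\rho\le R\le\kappa^{-1}$ and $|\mathfrak a|\le\Lambda$ on $B_R$, then*

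$$\mathcal E(\rho)\le\kappa\big((\rho/R)^\alpha\Lambda+\rho^{-1}\big),\qquad \rho^{2-m}\int_{B_{\rho/2}}e\le\kappa\big(\mathcal E(\rho)^2+\rho^2\Lambda^2\big).$$

### a) A differential inequality

Let $\mathcal A\subset(\mathbb R^m\oplus S)\otimes S$ be the direct sum of $\{(s_i):\sum\gamma_is_i=0\}$ and $\Lambda^2S$. It contains no tensor of rank one, because $\gamma(v)$ is injective for $v\neq0$ and a skew tensor cannot have rank one. By (1.3),

$$\xi=\big((\nabla_{A,i}\mathfrak a)_i,\ ([\mathfrak a_j,\mathfrak a])_j\big)$$

is a jet, and $|\xi|^2=e$.

Let $f$ be a smooth invariant function on $V$. Differentiating $f(\operatorname{Ad}(e^{t\zeta})a)=f(a)$ twice gives

$$f''([\zeta,a],[\zeta,a])=-f'([\zeta,[\zeta,a]]).$$

Put $v_i=\nabla_{A,i}\mathfrak a-\omega_i\mathfrak a$. The chain rule and (1.3) then give

$$\Delta f(\mathfrak a)=\sum_if''(v_i,v_i)+\sum_jf''([\mathfrak a_j,\mathfrak a],[\mathfrak a_j,\mathfrak a])+f'\Big(\mathcal Q\mathfrak a-2\sum_i\omega_i\nabla_{A,i}\mathfrak a\Big). \tag{3.1}$$

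Here $\mathcal Q$ is a bounded endomorphism of $S$, made from $\mathcal R$ and $\omega$.

Take $f=u_p$ with $|p|\le2\Lambda$. Then $|f'|\le c_0\Lambda$, so the right side of (3.1) differs from $H_f(\mathfrak a;\xi)$ by at most $c_0\Lambda(\Lambda+\sqrt e)$. Hence

$$\Delta u_p(\mathfrak a)\ge c\,e-c_0\Lambda^2 . \tag{3.2}$$

The mean value inequality and Green's formula turn this into

$$\sup_{B_{\rho/2}}D_p(\mathfrak a)^2+\int_{B_{\rho/2}}|x|^{2-m}e\le c_0\operatorname{av}_{B_\rho}D_p(\mathfrak a)^2+c_0\rho^2\Lambda^2 . \tag{3.3}$$

### b) Proof of Proposition 3.1

Taking $p=0$ shows that $\mathcal E\le\Lambda$. So a minimizing $p$ has $|p|\le2\Lambda$, and (3.3) gives the second inequality. The first takes three steps.

Step 1: By Fubini's theorem and (3.3),

$$\int_0^{\rho/2}\Big(s^{2-m}\int_{B_s}e\Big)\frac{ds}s\le c_0\big(\mathcal E(\rho)^2+\rho^2\Lambda^2\big).$$

Given $\vartheta\le\frac1{16}$, there is thus $s\in[2\vartheta\rho,\frac12\rho]$ with

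$$s^2\operatorname{av}_{B_s}e\le c_0|\ln\vartheta|^{-1}\big(\mathcal E(\rho)^2+\rho^2\Lambda^2\big). \tag{3.4}$$

Step 2: For each $b\in V$, the function $D_b(\mathfrak a)$ has gradient at most $\sqrt e+c_0\Lambda$. The distance between $[\mathfrak a](x)$ and $[\mathfrak a](x')$ is the supremum over $b$ of the difference between the values of these functions at $x$ and $x'$. The Poincaré inequality, in its Riesz potential form, therefore bounds the mean square of this distance over $B_s\times B_s$ by $c_0s^2\operatorname{av}_{B_s}(e+\Lambda^2)$.

It follows that there is a point $x'\in B_s$ such that $b=\mathfrak a(x')$ obeys

$$\operatorname{av}_{B_s}D_b(\mathfrak a)^2\le c_0s^2\operatorname{av}_{B_s}(e+\Lambda^2),\qquad e(x')\le3\operatorname{av}_{B_s}e .$$

The second bullet of Proposition 2.1 gives $q\in\mathcal C$ with $|q|\le2\Lambda$ and

$$|q-b|^2\le c_0\sqrt{e(x')}\le c_0\big(s^2\operatorname{av}_{B_s}e+s^{-2}\big). \tag{3.5}$$

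Step 3: Apply (3.3) on $B_s$ with $p=q$, and use (3.4). The result is

$$\mathcal E(\vartheta\rho)^2\le c_0|\ln\vartheta|^{-1}\mathcal E(\rho)^2+c_0\rho^2\Lambda^2+c_0(\vartheta\rho)^{-2}.$$

For small $R$, the first constant depends only on $m$ and the constant in Proposition 2.1. Fix $\vartheta$ so that the first coefficient is at most $\frac14$. Then

$$\mathcal E(\vartheta\rho)\le\tfrac12\mathcal E(\rho)+c_0(\rho\Lambda+\rho^{-1}).$$

Iterating from $\rho=R$ proves the first inequality with $\alpha=\ln2/|\ln\vartheta|$. ∎

### c) The estimate in Theorem 1.3

The inner product of (1.3) with $\mathfrak a$ gives

$$\tfrac12\Delta|\mathfrak a|^2=e+\langle\mathcal R\mathfrak a,\mathfrak a\rangle . \tag{3.6}$$

On closed $X$, this implies $\sup|\mathfrak a|\le c_0r$. Proposition 3.1, with $\Lambda=c_0r$ and a fixed $R$, is then the required estimate.

## 4. Harmonic sections of $(S\otimes\mathfrak t)/W$

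In this section $W$ is any subgroup of the Weyl group. Its inverse image in the normalizer of $T$ is a compact group with Lie algebra $\mathfrak t$. So Proposition 2.1 applies to $(S\otimes\mathfrak t)/W$, where every element is commuting.

Let $\nu$ be a continuous section over an open set. Fix a point $x$ and a representative $p$ of $\nu(x)$, with stabilizer $W_p$. Near $x$, $\nu$ has a unique continuous lift through $p$ to $(S\otimes\mathfrak t)/W_p$. Split this lift orthogonally as $\bar\nu+w$, where $\bar\nu$ is its single valued component in the $W_p$-fixed subspace. Call $\nu$ *harmonic* if, for every $x$, $\bar\nu$ is smooth and obeys $\mathcal D\bar\nu=0$ near $x$.

The stabilizers at points near $x$ are subgroups of $W_p$. Hence, if $\nu$ is harmonic, then $w$ is harmonic for $W_p$ and has the same singular set near $x$. If $x\notin Z$, then $w$ vanishes near $x$. Off $Z$, therefore, $\nu$ lifts locally to smooth solutions of $\mathcal D\nu=0$, and these obey $\nabla^\dagger\nabla\nu+\mathcal R\nu=0$.

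**Proposition 4.1**: *Let $\nu$ be harmonic.*

- *The set $Z$ is $(m-2)$-rectifiable, and $|\nabla\nu|$ is locally square integrable.*
- *Let $f$ be a smooth, $W$-invariant function on the total space of $S\otimes\mathfrak t$. The distributional differential and Laplacian of $f(\nu)$ are given by their pointwise values off $Z$.*
- *Let $\Omega$ be a smooth section of $\Lambda^2TX\otimes\operatorname{End}(S)$. The distributional divergence of the vector field $\sum_l\langle\Omega^{kl}\nu,\nabla_l\nu\rangle$ is its pointwise divergence off $Z$, namely*
$$\sum_{k,l}\Big(\langle\Omega^{kl}\nabla_k\nu,\nabla_l\nu\rangle+\langle(\nabla_k\Omega^{kl})\nu,\nabla_l\nu\rangle+\tfrac12\langle\Omega^{kl}\nu,[\nabla_k,\nabla_l]\nu\rangle\Big).$$

The proof is by induction on $|W|$ and occupies the next three subsections. The assertions are local, and they hold for $\bar\nu+w$ if they hold for $w$. So it is enough to treat, on a ball, a harmonic section $w\not\equiv0$ with no $W$-fixed component.

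Let $Y$ be the zero set of $w$. Off $Y$ the stabilizers are proper subgroups, so the proposition holds there by induction. Set $\nabla w=0$ on $Y$. Section 4c shows that $Y$ is a null set.

### a) Integration across $Y$

Let $f_\varepsilon$ be a convex function of $|w|$ that vanishes near $0$. Choose its second derivative to lie in $[0,1]$ and to equal 1 where $|w|\ge\varepsilon$. The second bullet holds for $f_\varepsilon$, since $f_\varepsilon(w)$ vanishes near $Y$. It gives

$$\Delta f_\varepsilon(w)\ge\tfrac12|\nabla w|^2\,1_{\{|w|\ge2\varepsilon\}}-c_0|w|^2 .$$

Integrate against a cutoff and let $\varepsilon\to0$ to see that $|\nabla w|$ is locally square integrable.

Now let $\eta_\varepsilon=\eta(|w|/\varepsilon)$, where $\eta$ vanishes near $0$ and equals 1 on $[1,\infty)$. The space in which $w$ takes its values has no fixed vectors. So any smooth invariant $f$ has vanishing fiber derivative along the zero section of that space. The functions

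$$f(x,0)+\eta_\varepsilon\cdot\big(f(x,w)-f(x,0)\big)$$

are consequently bounded in $C^2$ as functions of $(x,w)$. The second bullet holds for them, and dominated convergence gives it for $f$.

For the third bullet, multiply the vector field by $\eta_\varepsilon$. The extra term in the divergence is at most $c_0|\nabla w|^21_{\{0<|w|<\varepsilon\}}$, which tends to zero in $L^1$.

The second bullet has two further consequences. First, (3.2) holds for $w$ as a distributional inequality. Second, by smooth approximation, each $D_b(w)$ has the gradient bound used in Step 2 of Section 3b. The proof of Proposition 3.1 thus applies to $w$. Its term $\rho^{-1}$ is absent, because (3.5) is not needed. In particular, for balls centered at a point of $Y$,

$$\sup_{B_\rho}|w|\le c_0(\rho/R)^\alpha\sup_{B_R}|w| \tag{4.1}$$

with some $\alpha>0$.

### b) The frequency function

Fix a center, and put

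$$h(\rho)=\int_{\partial B_\rho}|w|^2,\qquad I(\rho)=\int_{B_\rho}\big(|\nabla w|^2+\langle\mathcal Rw,w\rangle\big).$$

The second bullet with $f=\frac12|w|^2$ shows that, for almost every $\rho$,

$$I=\int_{\partial B_\rho}\langle w,\nabla_\rho w\rangle,\qquad (\rho^{1-m}h)'=\rho^{1-m}\big(2I+O(\rho)h\big). \tag{4.2}$$

Since $I\ge-c_0\int_{B_\rho}|w|^2$, integration gives $s^{1-m}h(s)\le2\rho^{1-m}h(\rho)$ for small $s\le\rho$. Hence $\int_{B_\rho}|w|^2\le c_0\rho h$.

Let $f$ now be a compactly supported function on $X$, with Hessian $f_{ij}$. Apply the third bullet with

$$\Omega^{kl}=\sum\delta^{ikl}_{jst}\,f_{ij}\,\gamma_t^\dagger\gamma_s ,$$

where $\delta$ is the antisymmetrized Kronecker symbol. Antisymmetry gives $\sum_k\nabla_k\Omega^{kl}=O(|df|)$. In a frame that diagonalizes the Hessian, the Clifford relations and $\mathcal Dw=0$ give

$$\sum\langle\Omega^{kl}\nabla_kw,\nabla_lw\rangle=2\sum_if_{ii}\Big(\Big|\sum_{k\ne i}\gamma_k\nabla_kw\Big|^2-\sum_{k\ne i}|\nabla_kw|^2\Big)=2\sum_if_{ii}\big(2|\nabla_iw|^2-|\nabla w|^2\big).$$

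The integral of this expression is thus at most $c_0\int(|df||w||\nabla w|+|\nabla df||w|^2)$ in absolute value. Take $df=\chi(\rho)\rho\,d\rho$, and let $\chi$ tend to the characteristic function of an interval. The result is

$$I'=2\int_{\partial B_\rho}|\nabla_\rho w|^2+\frac{m-2}\rho I+O(\rho|I|+h). \tag{4.3}$$

Where $h>0$, define $N=\rho I/h$, so that $N\ge-c_0\rho^2$. Put $\tilde N=e^{c_0\rho^2}(1+N)$ with $c_0$ large. Equations (4.2) and (4.3) give

$$\tilde N'\ge\frac2{\rho h}\int_{\partial B_\rho}|\rho\nabla_\rho w-Nw|^2,\qquad \big(\ln(\rho^{1-m}h)\big)'=\frac{2N}\rho+O(\rho). \tag{4.4}$$

If $h$ is positive at one radius, (4.4) bounds $N$ and keeps $h$ positive at all smaller radii. So the interior of $Y$ is closed, and hence empty.

Fix a compact set $K\subset Y$ and allow constants to depend on $K$ and $w$. By continuity in the center and (4.4), $N\le c_0$ for all centers in $K$ and all small radii. For such balls,

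$$\rho^m\sup_{B_{6\rho}}|w|^2+\rho h(\rho)+\rho^2\int_{B_\rho}|\nabla w|^2\le c_0\int_{B_\rho}|w|^2 . \tag{4.5}$$

### c) Rectifiability of $Y$

Put $k=m-2$. Work in coordinates in which Euclidean and Riemannian distances agree within a factor of 2, and let $\mathbb B_\rho(x)$ denote a Euclidean ball. For a measure $\mu$, put

$$\beta_\mu(x,\rho)^2=\inf_\Pi\ \rho^{-k-2}\int_{\mathbb B_\rho(x)}\operatorname{dist}(\cdot,\Pi)^2d\mu ,$$

where $\Pi$ runs over affine $k$-planes. Two published results are used.

- A Borel set $F$ with $\mathcal H^k(F)<\infty$ is $k$-rectifiable if $\mu=\mathcal H^k|_F$ obeys $\int_0^1\beta_\mu(x,\rho)^2\,d\rho/\rho<\infty$ at $\mu$-almost every $x$ (Azzam and Tolsa [AT]).
- A closed set is $k$-rectifiable if each of its closed subsets of finite $\mathcal H^k$ measure is $k$-rectifiable (De Lellis and Fleschler [DF]).

A set of finite $\mathcal H^k$ measure has bounded upper density almost everywhere. It therefore suffices to prove that

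$$\int\!\!\int_0^{\rho_0}\beta_\mu(x,\rho)^2\,\frac{d\rho}\rho\,d\mu(x)<\infty \tag{4.6}$$

for some $\rho_0>0$, whenever $\mu$ is a measure on $K$ with $\mu(\mathbb B_\rho(x))\le c_0\rho^k$. This takes three steps.

Step 1: Let $x\in K$, let $v_1,\dots,v_{m-1}$ be orthonormal in the coordinates, and let $t_1,\dots,t_{m-1}$ be real numbers. Put $f^2=\sum_j|\nabla_{v_j}w+t_jw|^2$. This step proves that

$$\int_{B_\rho(x)}f^2\ge c\rho^{-2}\int_{B_\rho(x)}|w|^2 . \tag{4.7}$$

Rescale so that $\rho=1$ and $\int_{B_1}|w|^2=1$. If some $|t_j|$ is large, (4.7) follows from the gradient bound in (4.5).

Otherwise, use $\mathcal Dw=0$ to solve for the derivative in the remaining direction. This gives $|d|w||\le|\nabla w|\le c_0(|w|+f)$ almost everywhere. By (4.1) and (4.5), $|w|\le c_0\varepsilon^\alpha$ on $B_\varepsilon$. Gronwall's inequality along the rays leaving $B_\varepsilon$ then gives

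$$1\le c_0\varepsilon^\alpha+c_\varepsilon\|f\|_{L^2(B_1)} ,$$

where $c_0$ does not depend on $\varepsilon$. A small fixed $\varepsilon$ yields (4.7).

Step 2: For a center $x'\in K$ and a small radius $R$, put

$$\mathcal P_{x'}(R)=R^2+\int_0^R(\rho/R)^m\tilde N'(\rho)\,d\rho,\qquad Q_{x'}(x'')=\nabla_{x''-x'}w-N(R)\,w .$$

Since $\tilde N$ is bounded and nondecreasing, $\int_0^{R_0}\mathcal P_{x'}(R)\,dR/R\le c_0$. This step proves that

$$\int_{B_R(x')}|Q_{x'}|^2\le c_0\mathcal P_{x'}(R)\int_{B_R(x')}|w|^2 . \tag{4.28}$$

On $\partial B_\rho(x')$, write $Q_{x'}$ as the sum of $\rho\nabla_\rho w-N(\rho)w$, of $(N(\rho)-N(R))w$, and of a term of size $O(\rho^2|\nabla w|)$. The first term is bounded by (4.4). For the second, use

$$|N(R)-N(\rho)|^2\le c_0\Big(R^2+\int_\rho^R\tilde N'\Big).$$

In both cases, use $h(\rho)\le2(\rho/R)^{m-1}h(R)$ and integrate in $\rho$. The third term is bounded by (4.5). The total is at most $c_0Rh(R)\mathcal P_{x'}(R)$, and (4.5) completes the claim.

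Step 3: Fix $x\in K$ and take $R=4\rho$. Let $b$ be the barycenter of $\mu$ on $\mathbb B_\rho(x)$. Let $\lambda_1\ge\dots\ge\lambda_m$ be the eigenvalues of $\int_{\mathbb B_\rho(x)}(x'-b)^{\otimes2}d\mu(x')$, with orthonormal eigenvectors $v_j$. Then $\beta_\mu(x,\rho)^2=\rho^{-m}(\lambda_{m-1}+\lambda_m)$.

Assume that $\lambda_{m-1}>0$. For $j\le m-1$ there are constants $t_j$ such that, on $B_\rho(x)$,

$$\int_{\mathbb B_\rho(x)}\langle x'-b,v_j\rangle\,Q_{x'}\,d\mu(x')=-\lambda_j(\nabla_{v_j}w+t_jw).$$

The Cauchy–Schwarz inequality gives $\lambda_j|\nabla_{v_j}w+t_jw|^2\le\int_{\mathbb B_\rho(x)}|Q_{x'}|^2d\mu(x')$. Sum over $j$ and integrate over $B_\rho(x)$. By Steps 1 and 2 and (4.5),

$$\beta_\mu(x,\rho)^2\le c_0\rho^{-k}\int_{\mathbb B_\rho(x)}\mathcal P_{x'}(4\rho)\,d\mu(x').$$

Integrate against $d\mu(x)\,d\rho/\rho$. Fubini's theorem and the growth bound on $\mu$ give (4.6).

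Thus $Y$ is $k$-rectifiable. So is $Z-Y$, by induction, and Proposition 4.1 is proved. ∎

## 5. Convergence

Sections 5a and 5b treat sequences of solutions to (1.3). They prove the first three bullets of Theorem 1.1 and finish the proof of Theorem 1.3. Sections 5c and 5d prove Theorem 1.2 and the last bullet of Theorem 1.1.

### a) The limit

The sections $a_n$ are uniformly bounded. By (3.6), $|\nabla_{A_n}a_n|$ is bounded in $L^2$. By Section 3c, the orbits $[a_n]$ on any small $B_\rho$ lie within $c_0(\rho^\alpha+(r_n\rho)^{-1})$ of a single commuting orbit.

The Arzelà–Ascoli argument gives a subsequence that converges uniformly on $X$. Its limit $\nu$ is an $\alpha$-Hölder section of $(S\otimes\mathfrak t)/W$ with $L^2$ norm 1.

Fix $x$ and a representative $p$ of $\nu(x)$, with stabilizer $L$. The group $L$ is the centralizer of a torus. It is therefore connected, and the center of $\mathfrak l$ is the $W_p$-fixed part of $\mathfrak t$. Let $\operatorname{pr}$ denote the projection to this center.

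On a small ball $B$ about $x$, and for large $n$, $D_p(a_n)$ is as small as desired. The frames in which $a_n=p+y_n+z_n$ define a reduction of $P|_B$ to $L$. This is the reduction in Theorem 1.2, and $\mathfrak c_n=r_nz_n$. Note that $z_n\to0$ uniformly.

Drop the index $n$ for the moment. The vector $v_i=\nabla_{A,i}a-\omega_ia$ is the sum of $[\mathfrak b_i,a]$ and a vector normal to the orbit at $p$. So $\mathfrak b_i$ is the $\zeta'$ that Lemma 2.2 assigns to $v_i$. As $(\omega_ia)^1=\omega_iz$, it follows that

$$|\mathfrak b|\le c_0\big(|(\nabla_Aa)^1|+|z|\big). \tag{5.1}$$

The component $\bar a=\operatorname{pr}a$ obeys

$$\nabla_i\bar a=\operatorname{pr}\nabla_{A,i}a-\operatorname{pr}[\mathfrak b_i,z]. \tag{5.2}$$

The last term tends to zero in $L^2$, so $\mathcal D\bar a_n\to0$ in $L^2(B)$. Also $\bar a_n\to\bar\nu$ uniformly. Therefore $\mathcal D\bar\nu=0$, and $\nu$ is harmonic. For solutions to (1.1), the identity (1.2) gives $d_{A_n}a_n\to0$ in $L^2$, so $\bar\nu$ is closed as well.

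By Proposition 4.1, $Z$ is $(m-2)$-rectifiable. Thus $\mathcal H^{m-1}(Z)=0$, and $X-Z$ is connected. The stabilizers over $X-Z$ are then all conjugate to one group $W_0$. The representatives of $\nu$ with stabilizer $W_0$ form a finite principal covering of $X-Z$, whose group is the normalizer of $W_0$ modulo $W_0$. The associated bundle with fiber $\mathfrak t^{W_0}$ is $\mathcal I$, and $\nu$ is a section of $S\otimes\mathcal I$.

### b) The energy

Integrate (3.6), and apply the second bullet of Proposition 4.1 to $\frac12|\nu|^2$. The result is

$$\int_X\big(|\nabla_{A_n}a_n|^2+r_n^2|[a_n,a_n]|^2\big)=-\int_X\langle\mathcal Ra_n,a_n\rangle\ \longrightarrow\ -\int_X\langle\mathcal R\nu,\nu\rangle=\int_X|\nabla\nu|^2 .$$

Near a point of $X-Z$, one has $\bar\nu=\nu$. There (5.2) shows that $\operatorname{pr}\nabla_{A_n}a_n$ converges weakly in $L^2$ to $\nabla\nu$. A partition of unity then gives

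$$\liminf\int_X|\nabla_{A_n}a_n||\nabla\nu|\ge\int_X|\nabla\nu|^2 .$$

The last two displays imply that

$$\int_X\Big(\big(|\nabla_{A_n}a_n|-|\nabla\nu|\big)^2+r_n^2|[a_n,a_n]|^2\Big)\to0 .$$

The bound for $\int_{B_\rho}|\nabla\nu|^2$ is now the limit of the estimate in Theorem 1.3. ∎

### c) Exponential decay

Return to the ball $B$ and drop the index $n$. Put $\xi=\big((\nabla_{A,i}a)_i,\ (r[a_j,a])_j\big)$. The formula (3.1) holds for $a$, with $r[a_j,a]$ in place of $[\mathfrak a_j,\mathfrak a]$. Suppose that $D=D_p(a)\le\delta$ on $B$.

Apply (3.1) to the functions $|z|^2$ and $D^2$. Endomorphisms of $S$ preserve the splitting of $V$, so $(\omega_ia)^1$ and $(\mathcal Qa)^1$ are $O(|z|)$. Lemma 2.2 then gives

$$\Delta|z|^2\ge c|\xi^1|^2-c_0|z|^2(|\xi|^2+1),\qquad \Delta D^2\ge c|\xi|^2-c_0,$$

$$|d|z|^2|\le c_0|z|(|\xi^1|+|z|),\qquad |dD^2|\le c_0\delta(|\xi|+1).$$

Put $U=|z|^2(1+\ell D^2)$. Choose $\ell$ so large that $\ell|z|^2\Delta D^2$ absorbs the negative multiple of $|z|^2|\xi|^2$. Then shrink $B$ so that $\ell\delta$ is small, which absorbs the cross term. The result is $\Delta U\ge c|\xi^1|^2-c_0|z|^2$.

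The third bullet of Lemma 2.2 gives $|\xi^1|\ge cr|z|$. So for large $r$,

$$\Delta U\ge c\big(|\xi^1|^2+r^2U\big). \tag{5.3}$$

Let $\rho$ be the radius of $B$. Compare $U$ with $c_0\exp(\varepsilon r(|x|^2-\rho^2))$ for a small $\varepsilon$. The maximum principle gives $U\le c_0e^{-cr}$ on $B_{\rho/2}$. Green's formula, (5.3) and (5.1) then give

$$|z|(x')^2+\int_{B_{\rho/4}}\operatorname{dist}(x',\cdot)^{2-m}|\mathfrak b|^2\le c_0e^{-cr}\qquad\text{for all }x'\in B_{\rho/4}. \tag{5.4}$$

After $B$ is shrunk, this proves the first bullet of Theorem 1.2.

### d) Smooth convergence

Assume now that the pairs solve (1.1). The argument has three parts.

*Part 1*: This part defines $\Theta$ and proves that $|F_{A_n}|\le c_0r_n^2$ near each $x\notin\Theta$.

The following standard consequence of Uhlenbeck's gauge theorem [U] and elliptic regularity is needed. Suppose that $|F_A|\le c_0s^{-2}$ and $|a|\le c_0$ on a ball of radius $s\le r^{-1}$. After rescaling by $s$, the equations read $F_A^+=(sr)^2(a\wedge a)^+$ and $\mathcal D_Aa=0$. The rescaled pair is then bounded in every $C^k$ on the half ball, in a suitable gauge.

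Pass to a subsequence so that the measures $|F_{A_n}-\mathfrak a_n\wedge\mathfrak a_n|^2$ converge. Let $\varepsilon_G>0$ be a lower bound for $\int|F|^2$ over nonflat anti-self dual $G$ connections on $\mathbb R^4$. Define $\Theta$ to be the set of points where $\nu$ is not regular and the limit measure has an atom of mass at least $\varepsilon_G$. By (1.2), $\Theta$ has at most $E/\varepsilon_G$ points.

Fix $x\notin\Theta$, and take a ball $B_\rho$ about $x$ on which (5.4) holds. If $\nu(x)$ is not regular, require also that the closed ball have mass less than $\varepsilon_G$. Let $M_n$ be the maximum of $(\rho-\operatorname{dist}(x,\cdot))^2|F_{A_n}|$ on this ball, attained at $x_n$.

Suppose that $M_n/r_n^2\to\infty$ along a subsequence. Rescale about $x_n$ by $s_n=|F_{A_n}(x_n)|^{-1/2}$, and note that $s_nr_n\to0$. The rescaled curvature has norm 1 at the origin and norm at most 4 on the ball of radius $\frac12\sqrt{M_n}$. The rescaled $\mathfrak a_n\wedge\mathfrak a_n$ tends uniformly to zero. So a subsequence of the rescaled pairs converges smoothly on $\mathbb R^4$. The limit connection is anti-self dual and not flat, and its energy is at most the mass of the closed ball.

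If $\nu(x)$ is not regular, this contradicts the choice of the ball. Suppose that $\nu(x)$ is regular, so that $L=T$. By (5.4), the rescaled $\mathfrak b_n$ tend to zero in $L^2$ on compact sets, and so the limit connection reduces to $T$. Its curvature is then a square integrable harmonic form on $\mathbb R^4$, and hence zero. This is again a contradiction. Thus $M_n\le c_0r_n^2$.

*Part 2*: By Part 1, the pairs $(A_n,a_n)$ are bounded in every $C^k$ after rescaling balls of radius $cr_n^{-1}$ near $x$ to unit size. The reduction to $L$ is a smooth function of $a_n$, so $\hat A_n$, $\mathfrak b_n$ and $z_n$ obey the same kind of bounds. Interpolation with (5.4) shows that $\mathfrak b_n$, $z_n$ and all their covariant derivatives are exponentially small.

By (5.2), $\mathcal D\bar a_n\to0$ in every $C^k$. Elliptic estimates then give $\bar a_n\to\bar\nu$ smoothly near $x$.

The 2-form $\operatorname{pr}F_{\hat A_n}$ is closed. Since $\operatorname{pr}$ annihilates $[\mathfrak l,\mathfrak g]$, it can be written as

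$$\operatorname{pr}F_{\hat A_n}=\operatorname{pr}(F_{A_n}-\mathfrak a_n\wedge\mathfrak a_n)+\operatorname{pr}(\mathfrak c_n\wedge\mathfrak c_n-\mathfrak b_n\wedge\mathfrak b_n). \tag{5.5}$$

The first term on the right is anti-self dual, and the square of its $L^2$ norm is at most $E$. The second tends to zero in every $C^k$. Elliptic estimates for closed 2-forms with given self-dual part therefore bound (5.5) in every $C^k$ on a smaller ball. This completes the proof of Theorem 1.2. ∎

*Part 3*: Suppose that $\nu$ is regular somewhere. The regular set is open, so it meets the connected set $X-Z$. Hence it equals $X-Z$, and it is disjoint from $\Theta$.

At each point of $X-Z$, $L=T$ and $\operatorname{pr}$ is the identity on $\mathfrak l$. By Part 2, every subsequence has a further subsequence along which the abelian connections $\hat A_n$ converge smoothly near that point, in Coulomb gauge. Meanwhile $\mathfrak b_n\to0$, $z_n\to0$ and $\bar a_n\to\nu$ smoothly.

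The standard patching argument [DK, Section 4.4.2] now gives one subsequence, and automorphisms of $P|_{X-Z}$, such that the pairs converge smoothly on compact sets to some $(A_\Delta,a_\Delta)$.

Locally, $A_\Delta$ reduces to $T$ and $a_\Delta$ is a lift of $\nu$. Since $\nu$ is regular, the resulting local inclusion of $\mathfrak t$ in $\operatorname{ad}P$ is determined by the requirement that it send this lift to $a_\Delta$. These inclusions therefore patch to give $\sigma_\Delta$.

Finally, $\mathfrak a_n\wedge\mathfrak a_n=O(r_n^2|z_n|)$ tends to zero on compact subsets of $X-Z$. So (1.1) gives $F_{A_\Delta}^+=0$, and (1.2) with Fatou's lemma gives $\int_{X-Z}|F_{A_\Delta}|^2\le E$. This completes the proof of Theorem 1.1. ∎
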